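\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}

\theoremstyle{definition}
\newtheorem*{notat}{Notation}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Nm}{\mathrm{N}}

\title{The even case of the Fermat equation of signature $(r,r,p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for every prime $r\geq 5$ and every odd integer $C$, the equation $x^r+y^r=Cz^p$ has no non-trivial primitive solution with $z$ even once the prime $p$ is large enough. In particular, for each $m\geq 3$, only finitely many perfect powers of exponent at least $4$ are sums of two coprime odd $m$-th powers. Earlier results required $r$ to be small, or to satisfy hypotheses on class numbers and on the splitting of $2$. We also prove a related result for signatures $(q,r,p)$.
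\end{abstract}

\maketitle

\section{Introduction}

Let $A$, $B$ and $C$ be non-zero integers, and let $q,r,p\geq 2$. The generalised Fermat equation of signature $(q,r,p)$ is
\begin{equation}\label{gfe}
Ax^q+By^r=Cz^p.
\end{equation}
An integral solution $(a,b,c)$ will be called \emph{non-trivial} if $abc\neq 0$, and \emph{primitive} if $Aa$ and $Bb$ are coprime. The basic finiteness result concerns a fixed signature.

\begin{thm}[Darmon--Granville {\cite[Theorem~2]{DG}}]\label{dg}
If $1/q+1/r+1/p<1$, then \eqref{gfe} has only finitely many primitive solutions.
\end{thm}

Much less is known when an exponent is allowed to vary. A case that has received particular attention is
\begin{equation}\label{rrp}
x^r+y^r=Cz^p,
\end{equation}
where $r$ is a fixed odd prime and $p$ is a varying prime. For $C=1$ and $p\geq 3$, Beal's conjecture predicts that there are no non-trivial primitive solutions. The problem splits according to the parity of $z$. When $z$ is odd, the modular method is obstructed by the solution $(1,0,1)$; see \cite{Dar,BCDF2}. This paper is about the other half of the problem, in which $z$ is even. For $r=3$, it was solved by Kraus.

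\begin{thm}[Kraus \cite{Kra}]\label{kraus}
If $p\geq 17$ is prime, then $x^3+y^3=z^p$ has no non-trivial primitive solution with $z$ even.
\end{thm}

Similar statements have been obtained for a few small values of $r$ by computing spaces of modular forms; see, for instance, \cite{BCDF1} for $r=5$ and \cite{BCDF2} for $r=11$. Mocanu \cite{Moc} and Freitas and Najman \cite{FN} treated the even case for large $p$ under hypotheses on class numbers and on the behaviour of $2$ in $\Q(\zeta_r)^+$. These hypotheses hold for many of the primes $r<150$, but are not known to hold for infinitely many $r$. More recently, Freitas \cite{Fre2} found infinitely many coefficients $C$ for which \eqref{rrp} has no non-trivial primitive solutions for large $p$. The preprint \cite{Leg} deals with solutions in which $z$ is odd and divisible by~$r$.

We settle the even case, for large $p$, with no hypothesis on $r$.

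\begin{thm}\label{main}
Let $r\geq 5$ be a prime and let $C$ be an odd integer. There exists a constant $p_0(r,C)$ such that, for every prime $p>p_0(r,C)$, equation \eqref{rrp} has no non-trivial primitive solution with $z$ even.
\end{thm}

\begin{corol}\label{powers}
Let $m\geq 3$ be an integer. There are only finitely many quadruples of integers $(x,y,z,n)$ such that $x$ and $y$ are odd and coprime, $z\neq 0$, $n\geq 4$ and $x^m+y^m=z^n$.
\end{corol}

Theorem~\ref{main} follows from two statements which pull in opposite directions. The first says that an even $z$ must be divisible by many other primes. It holds for more general signatures.

\begin{thm}\label{general}
Let $q$ and $r$ be odd primes, not both equal to $3$. Let $A,B,C$ be non-zero integers with $C$ odd, and let $\ell_0\nmid 2qrC$ be a prime. There exists a constant $p_1$, depending only on these data, with the following property. If $p>p_1$ is prime and $(a,b,c)$ is a non-trivial primitive solution of \eqref{gfe} with $c$ even, then $\ell_0$ divides $c$.
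\end{thm}

The second says that, for equation \eqref{rrp}, this cannot happen.

\begin{prop}\label{elliptic}
Let $r\geq 5$ be a prime, let $C\neq 0$, and let $\ell_0\nmid 2rC$ be a prime. If $p$ is a sufficiently large prime and $(a,b,c)$ is a non-trivial primitive solution of \eqref{rrp}, then $\ell_0\nmid c$.
\end{prop}

Proposition~\ref{elliptic} is an application of standard methods. It uses a Frey curve over $\Q(\zeta_r)^+$, in the manner of Freitas \cite{Fre1}, and Merel's theorem on torsion points \cite{Mer}. That argument breaks down at the prime $2$. The discriminant of the Frey curve contains a fixed power of $2$, so that $2$ survives level lowering, and one is left with newforms which have to be eliminated separately for each~$r$.

To prove Theorem~\ref{general}, we use instead a covering of the projective line of \emph{odd} degree. If $z$ is even, its Jacobian has toric reduction at $2$ and its $p$-torsion is unramified there. Level lowering then removes $2$ from the level, and the resulting congruence violates the Ramanujan bound for every newform that can occur. The prime $\ell_0$ is needed only to prove that the mod $p$ representation is irreducible.

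The use of hypergeometric abelian varieties in this subject, and the idea of propagating their modularity along congruences, are due to Darmon \cite{Dar}. They were developed in terms of hypergeometric motives by Golfieri and Pacetti \cite{GP}. The modularity of such motives is also the subject of the recent preprint \cite{Hyp}. We do not rely on it, and we claim no priority for the modularity statement that we need (Proposition~\ref{modular}). Our proof of that statement inserts ramification of large prime order, a device familiar from the work of Khare and Wintenberger \cite{KW}, and discards finitely many parameters by Faltings' theorem, as in \cite{FLHS}.

Finally, we point out two limitations. Because of the use of Faltings' theorem, our constants are not effective. Also, we prove nothing new about odd $z$, and Beal's conjecture in signature $(r,r,p)$ is not settled here.

\section{Galois representations of hypergeometric curves}\label{review}

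\begin{notat}
For each prime $s$, we fix an embedding $\bar\Q\hookrightarrow\bar\Q_s$ and write $\eps$ for the $s$-adic cyclotomic character. If $P$ is an abelian variety, we set $V_s(P):=T_s(P)\otimes\bar\Q_s$, and normalise Hodge--Tate weights so that those of $V_s(P)$ are $0$ and $1$. The semisimplified reduction of a representation $\rho$ is denoted by $\bar\rho$, and is always taken over $\bar\F_s$. A representation of the absolute Galois group $G_K$ of a totally real field $K$ is \emph{modular} if it is attached to a Hilbert newform of parallel weight $2$. The norm of a finite place $v$ is $\Nm v$.
\end{notat}

Let $N\geq 3$ be an odd integer. Put $F:=\Q(\zeta_N)$, let $K$ be its maximal real subfield, and let $\delta$ be the quadratic character of $F/K$. For $t\neq 0,1$, let $X_t$ be the closure in $\proj^1\times\proj^1$ of the curve
\begin{equation}\label{curve}
(1-Dy_1^N)(1-Dy_2^N)=t,\qquad D:=(1-t)^{(N+1)/2},
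\end{equation}
and let $J_t$ be its Jacobian. By the Jacobian criterion, these curves form a smooth family over $\Z[1/N][t,1/t(1-t)]$. The group $\mu_N\times\mu_N$ acts on them by scaling $y_1$ and $y_2$.

We will say that a $p$-torsion Galois module is \emph{finite} at a place $v$ if it comes from a finite flat group scheme over the ring of integers at $v$. For $v\nmid p$, this means that it is unramified. The next lemma is valid for $\ell=2$, and this is the reason for taking $N$ odd.

\begin{lem}\label{toric}
Let $t\in\Q\setminus\{0,1\}$, and let $\ell\nmid N$ be a prime with $v_\ell(t)>0$. Then $J_t$ has split toric reduction at the places of $F$ above $\ell$. If $p$ is an odd prime dividing $v_\ell(t)$, then $J_t[p]$ is finite at~$\ell$.
\end{lem}

\begin{proof}
We have $D\equiv 1\pmod \ell$, so the special fibre of \eqref{curve} is $(1-y_1^N)(1-y_2^N)=0$. This is a union of $2N$ lines meeting transversally in $N^2$ points, all rational over the residue field of $F$. At each of these points, the functions $u_i=1-Dy_i^N$ are \'etale coordinates, and the curve is given by $u_1u_2=t$. Thus the reduction of $J_t$ is split toric, and its monodromy pairing is $v_\ell(t)$ times the standard pairing on the homology of the dual graph \cite[Exp.~IX]{SGA7}.

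In the rigid uniformisation of $J_t$, the module $J_t[p]$ is an extension of a constant module by a power of $\mu_p$, given by the Kummer classes of the periods. The valuations of the periods are the values of the monodromy pairing. If $p\mid v_\ell(t)$, the periods are therefore units times $p$-th powers, and the extension is finite at the places of $F$ above $\ell$. As $F$ is unramified at $\ell$ and $p$ is odd, it is finite at $\ell$.
\end{proof}

A pair $(\psi,\varphi)$ of characters $\mu_N\to\bar\Q^\times$ will be called \emph{admissible} if $\psi\neq\varphi^{\pm1}$. Given such a pair, we set
\[
\chi_1:=\psi\varphi,\qquad \chi_2:=\psi\varphi^{-1},
\]
so that $\chi_1$ and $\chi_2$ are non-trivial. Let $W_{t,s}(\psi,\varphi)$ be the $(\chi_1,\chi_2)$-eigenspace of $V_s(J_t)$. For $t\in\Q$, this is a representation of $G_F$. It is the fibre at $t$ of a lisse sheaf $\mathcal W_s(\psi,\varphi)$ on $\Spec\Z[\zeta_N,1/Ns][t,1/t(1-t)]$.

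\begin{lem}\label{sheaf}
Let $(\psi,\varphi)$ be admissible.
\begin{enumerate}
\item The sheaf $\mathcal W_s(\psi,\varphi)$ has rank $2$. Its fibres are potentially semistable, with Hodge--Tate weights $\{0,1\}$ at every embedding.
\item Its local monodromies $\gamma_0,\gamma_1,\gamma_\infty$ at $t=0,1,\infty$ have eigenvalues $\{1,1\}$, $\{\psi(\zeta_N)^{\pm1}\}$ and $\{\varphi(\zeta_N)^{\pm1}\}$, respectively.
\item Its determinant is $\eps$.
\item Let $v\nmid Ns$ be a place of $F$ at which $t$ and $1-t$ are units. Regard characters of $\mu_N$ as characters of the residue field $k_v$ through the $N$-th power residue symbol, with value $0$ at $0$. Then the trace of $\Frob_v$ on $W_{t,s}(\psi,\varphi)$ is
\begin{equation}\label{trace}
-\psi(1-t)^{-1}\sum_{\substack{u_1,u_2\in k_v\\ u_1u_2=t}}\chi_1(1-u_1)\chi_2(1-u_2).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
The quotient of $X_t$ by $\mu_N\times\mu_N$ is the rational curve $u_1u_2=t$. The covering is branched at the four points where $y_1$ or $y_2$ is $0$ or $\infty$, and the local characters there are $\chi_1^{\pm1}$ and $\chi_2^{\pm1}$. These are non-trivial and come in inverse pairs. By the Chevalley--Weil formula, the eigenspace and each of its Galois conjugates have Hodge numbers $(1,1)$. This proves (1).

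If $D$ is replaced by $1$, the eigenspace in $H^1$ is the multiplicative convolution of the Kummer sheaves $\mathcal L_{\chi_1}(1-u)$ and $\mathcal L_{\chi_2}(1-u)$, up to a simultaneous inversion of the characters. This is the Gauss hypergeometric sheaf. By \cite[Theorem~8.4.2]{Katz}, its semisimplified local monodromy is trivial at $0$, is that of $1\oplus\mathcal L_{\chi_1\chi_2}(1-t)$ at $1$, and is that of $\mathcal L_{\chi_1}(t)\oplus\mathcal L_{\chi_2}(t)$ at $\infty$. Since $y_i^N=(1-u_i)/D$, reinstating $D$ tensors this sheaf with
\[
\mathcal L_{\chi_1\chi_2}(D)^{-1}=\mathcal L_\psi(1-t)^{-1}.
\]
This gives (2).

By (2), the determinant is geometrically constant, so it is a character of $G_F$. We can compute it over $F((t))$. There $J_t$ has split toric reduction, as in Lemma~\ref{toric}, and the eigenspace is an extension of $1$ by $\eps$. This proves (3).

The Weil pairing and (3) give
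\begin{equation}\label{dual}
W_{t,s}(\psi^{-1},\varphi^{-1})\cong W_{t,s}(\psi,\varphi)^\vee\otimes\eps\cong W_{t,s}(\psi,\varphi).
\end{equation}
The inversion of the characters mentioned above is therefore harmless, and (4) is the Lefschetz trace formula.
\end{proof}

Formula \eqref{trace} has three consequences that we will use. The traces do not depend on $s$. Replacing $N$ by an odd multiple only restricts the representation to a smaller Galois group. Lastly, two admissible pairs which are congruent modulo $s$ give isomorphic semisimplified reductions modulo~$s$.

We now descend from $F$ to $K$.

\begin{lem}\label{descent}
Let $t\in\Q\setminus\{0,1\}$ with $v_2(t)>0$, let $s$ be an odd prime, and let $W=W_{t,s}(\psi,\varphi)$. Then $W$ is irreducible on every open subgroup of $G_F$. It has exactly two extensions $\rho$ and $\rho\otimes\delta$ to $G_K$. Both are subrepresentations of $V_s(J_t)$ and have determinant $\eps$. At a place $v\mid 2$ of $K$, the semisimplification of $\rho|_{G_{K_v}}$ is $\eta\oplus\eta\eps$, where $\eta$ is unramified and $\eta^2=1$.
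\end{lem}

\begin{proof}
By Faltings' theorem \cite{Fal}, $W$ is semisimple on every open subgroup. By Lemma~\ref{toric}, every open subgroup contains an element of inertia above $2$ acting as a non-trivial unipotent. This proves irreducibility.

Let $\sigma\in G_K$ be a complex conjugation. Then $\sigma W=W_{t,s}(\psi^{-1},\varphi^{-1})$, which is isomorphic to $W$ by \eqref{dual}. Hence $W$ has two extensions $\rho$ and $\rho\otimes\delta$, and their sum is $W\oplus\sigma W\subseteq V_s(J_t)$.

We know that $\det\rho$ is $\eps$ or $\eps\delta$, so it suffices to show that $\rho(\sigma)$ is not scalar. Let $\langle\ ,\ \rangle$ be the Weil pairing, and put $\Phi(x,y):=\langle x,\sigma y\rangle$ for $x,y\in W$. The Weil pairing is alternating and $\eps(\sigma)=-1$, so $\Phi$ is symmetric. It is non-degenerate and satisfies
\[
\Phi(gx,\sigma g\sigma y)=\eps(g)\Phi(x,y)\qquad(g\in G_F).
\]
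The form $(x,y)\mapsto\det(x,\rho(\sigma)y)$ satisfies the same identity. By Schur's lemma, it is a multiple of $\Phi$, and so it is symmetric. It would be alternating if $\rho(\sigma)$ were scalar.

Finally, the places above $2$ are unramified in $F/K$, and at such a place of $F$ the representation $W$ is a non-split extension of $1$ by $\eps$. Hence $\rho|_{G_{K_v}}$ is an extension of $\eta$ by $\eta'\eps$, with $\eta$ and $\eta'$ unramified of order at most $2$. Comparing determinants gives $\eta=\eta'$.
\end{proof}

For $t$ as in the lemma, we will say that $(\psi,\varphi)$ is \emph{modular at $t$} over $K$ if $\rho$ is modular. This does not depend on the choice of extension. Nor does it depend on $s$: if $\rho$ is attached to a newform $f$, then \eqref{trace} shows that the $s'$-adic representation of $f$ extends $W_{t,s'}(\psi,\varphi)$, for every odd prime~$s'$.

\section{The case of signature $(q,r,p)$}

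In this section we prove Theorem~\ref{general}. Let $q$ and $r$ be odd primes, not both $3$. Let $N_0$ be their least common multiple, and put $K_0:=\Q(\zeta_{N_0})^+$. We fix an admissible pair $(\psi,\varphi)$ of characters of $\mu_{N_0}$, where $\psi$ has order $q$ and $\varphi$ has order $r$. If $q\neq r$, any such pair is admissible. If $q=r\geq 5$, we can take $\psi=\varphi^2$.

Both modularity and level lowering will come from the following theorem, which builds on work of Kisin, of Gee, and of Barnet-Lamb, Gee and Geraghty. We say that an $s$-adic representation has \emph{weight two} at $v\mid s$ if it is potentially semistable there, with Hodge--Tate weights $\{0,1\}$ at every embedding.

\begin{thm}[Breuil--Diamond {\cite[Th\'eor\`eme~3.2.2]{BD}}]\label{bd}
Let $K$ be a totally real field and $s$ an odd prime. Let $\varrho:G_K\to\GL_2(\bar\F_s)$ be the reduction of a modular representation of determinant $\eps$. Suppose that $\varrho|_{G_{K(\zeta_s)}}$ is irreducible and, if $s=5$, that its projective image is not $\PSL_2(\F_5)$.
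\begin{enumerate}
\item Every lift of $\varrho$ which has determinant $\eps$, is ramified at only finitely many places, and has weight two at all $v\mid s$, is modular.
\item Let $\Sigma$ be a finite set of finite places containing those above $s$ and those where $\varrho$ ramifies. For $v\in\Sigma$, let $\rho_v$ be a lift of $\varrho|_{G_{K_v}}$ whose determinant agrees with $\eps$ on inertia, and which has weight two if $v\mid s$. Then $\varrho$ has a lift as in \textup{(1)} which is unramified outside $\Sigma$ and has, at each $v\in\Sigma$, the same inertial type and monodromy operator as $\rho_v$.
\end{enumerate}
\end{thm}

\subsection{Modularity}

\begin{prop}\label{modular}
For all but finitely many $t\in\Q\setminus\{0,1\}$ with $v_2(t)>0$, the pair $(\psi,\varphi)$ is modular at $t$ over $K_0$.
\end{prop}

Fix a prime $\ell>2400$ different from $q$ and $r$, and let $N$ be the least common multiple of $3$, $N_0$ and $\ell$. We use the notation of Section~\ref{review} for this $N$. The purpose of $\ell$ is to keep residual images large.

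\begin{lem}\label{image}
Let $s$ be an odd prime, and let $(\psi',\varphi')$ be a pair of characters of $\mu_N$ whose reductions modulo $s$ satisfy $\bar\psi'\neq(\bar\varphi')^{\pm1}$. Suppose that each of $\bar\psi'$ and $\bar\varphi'$ is trivial or of prime order, and that either $s=\ell$ or $\bar\varphi'$ has order $\ell$. Then, for all but finitely many $t\in\Q$, the reduction of $W_{t,s}(\psi',\varphi')$ is an irreducible representation of $G_F$ whose projective image has more than $120$ elements.
\end{lem}

\begin{proof}
Choose a lattice in $\mathcal W_s(\psi',\varphi')$. Let $G\subseteq\tilde G\subseteq\PGL_2(\bar\F_s)$ be the geometric and arithmetic projective monodromy groups of its reduction. They are finite, and $G$ is generated by the images of $\gamma_0,\gamma_1,\gamma_\infty$, whose product is $1$.

The group $G$ has no fixed point on $\proj^1(\bar\F_s)$. Indeed, by Lemma~\ref{sheaf}(2), a common eigenvector would give $\bar\psi'=(\bar\varphi')^{\pm1}$. In particular, $G$ is not cyclic, so none of the three generators is trivial. Their orders are therefore odd primes, and one of these orders is $\ell$.

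Every orbit of $G$ on $\proj^1(\bar\F_s)$ has at least $\ell$ points. A smaller orbit would be fixed pointwise by the generator of order $\ell$. It would then have at most two points, and so it would be fixed pointwise by all three generators, which we have excluded. The fixed points of the conjugates of a generator cover an orbit, and each conjugate has at most two of them. Hence each generator has at least $\ell/2$ conjugates in $G$.

Let $H_0\subseteq G$ be a subgroup which fixes a point or has at most $120$ elements. In the first case, $G/H_0$ maps onto an orbit, so each generator fixes a proportion at most $2/\ell$ of $G/H_0$. In the second case, the proportion fixed by a generator $\gamma$ is
\[
|\gamma^G\cap H_0|/|\gamma^G|\leq 240/\ell.
\]
In both cases it is less than $1/10$. By the Riemann--Hurwitz formula, the genus $g$ of the covering of the $t$-line attached to $G/H_0$ satisfies
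\[
\frac{2g-2}{[G:H_0]}\geq -2+\frac{9}{10}\left(\frac23+\frac23+1-\frac1\ell\right)>0.
\]

Suppose now that the conclusion fails at $t$, and let $H\subseteq\tilde G$ be the projective image of $G_F$ at $t$. The covering attached to $\tilde G/H$ has an $F$-point above $t$. The component through this point is geometrically the covering attached to $G/(G\cap H)$, and so it has genus at least $2$. There are finitely many possibilities for $H$, and Faltings' theorem \cite{Fal} leaves finitely many $t$ for each.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{modular}]
Let $\omega$ and $\xi$ be characters of $\mu_N$ of orders $3$ and $\ell$. We begin with the pair $(1,\omega)$. The elliptic curve
\[
E_t:\ Y^2+3XY+tY=X^3
\]
has discriminant $27t^3(1-t)$, and fibres of types $\mathrm I_3$, $\mathrm I_1$ and $\mathrm{IV}^*$ at $t=0,1,\infty$. Its local monodromies have traces $2,2,-1$, as do those of $\mathcal W_s(1,\omega)$. These traces force irreducibility, and an irreducible pair of matrices in $\SL_2$ is determined up to conjugacy by their traces and the trace of their product. The two sheaves are therefore geometrically isomorphic, and differ by a character of $G_F$. Over $F((t))$, both are extensions of $1$ by $\eps$, so this character is trivial. By the modularity of elliptic curves over $\Q$ \cite{BCDT} and solvable base change \cite{Lan}, the pair $(1,\omega)$ is modular at $t$ over $K$.

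We pass from $(1,\omega)$ to $(\psi,\varphi)$ in the five steps of Table~\ref{chain}.

\begin{table}[h!]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
From & To & $s$ & Orders of $\gamma_0,\gamma_1,\gamma_\infty$ modulo $s$\\
\hline\hline
$(1,\omega)$ & $(1,\omega\xi)$ & $\ell$ & $\ell,\ \ell,\ 3$\\
\hline
$(1,\omega\xi)$ & $(1,\xi)$ & $3$ & $3,\ 3,\ \ell$\\
\hline
$(1,\xi)$ & $(\psi,\xi)$ & $q$ & $q,\ q,\ \ell$\\
\hline
$(\psi,\xi)$ & $(\psi,\varphi\xi)$ & $r$ & $r,\ q,\ \ell$\\
\hline
$(\psi,\varphi\xi)$ & $(\psi,\varphi)$ & $\ell$ & $\ell,\ q,\ r$\\
\hline
\end{tabular}
\caption{A chain of congruences.}
\label{chain}
\end{table}

In each row, the two pairs are admissible, are congruent modulo $s$, and satisfy the hypotheses of Lemma~\ref{image}. We discard the finitely many $t$ which that lemma excludes for some row.

Let $\rho$ and $\rho'$ be $s$-adic representations of $G_K$ attached by Lemma~\ref{descent} to the two pairs in a row. The restrictions of $\bar\rho$ and $\bar\rho'$ to $G_F$ are isomorphic and irreducible. After twisting $\rho'$ by $\delta$ if necessary, we have $\bar\rho\cong\bar\rho'$. Since $s\mid N$, we have $K(\zeta_s)=F$, so Lemma~\ref{image} provides the hypotheses on the image in Theorem~\ref{bd}. By Lemma~\ref{sheaf}(1) and Theorem~\ref{bd}(1), if $\rho$ is modular, then so is $\rho'$.

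It follows that $(\psi,\varphi)$ is modular at $t$ over $K$. Let $\rho_0$ be a representation of $G_{K_0}$ attached to $(\psi,\varphi)$ at level $N_0$. Its restriction to $G_K$ is irreducible and modular, and $K/K_0$ is abelian. By solvable descent \cite{Lan} (see \cite[Lemma~1.4]{BLGHT}), $\rho_0$ is modular.
\end{proof}

\subsection{The reducible case}

The next two lemmas will each be applied twice, so we state them in some generality. From now on, $K$ is any totally real field, $S$ is a finite set of prime numbers and $g$ is a positive integer. A \emph{Frey pair} for a prime $p$ is a pair $(P,\rho)$, where
\begin{itemize}
\item $P$ is an abelian variety over $K$ of dimension at most $g$, such that $P[p]$ is finite at every finite place not above $S$;
\item $\rho$ is a two-dimensional subrepresentation of $V_p(P)$ with determinant $\eps$.
\end{itemize}
We always assume that $p>5$, that $p\notin S$ and that $p$ is unramified in $K$. Finiteness passes to subquotients, so $\bar\rho$ is finite at all places not above $S$, including those above $p$.

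\begin{lem}\label{reducible}
There exist integers $n_0$ and $p_2$, depending only on $K$ and $g$, with the following property. If $(P,\rho)$ is a Frey pair for $p>p_2$ and $\bar\rho$ is reducible, then one of the two characters of $\bar\rho$ has order dividing $n_0$.
\end{lem}

\begin{proof}
This is the usual argument with isogeny characters; compare \cite{FS}. Write $\bar\rho=\theta\oplus\theta'$. There is an even integer $e$, depending only on $g$, such that the eigenvalues of inertia on $V_p(P)$ at any $v\nmid p$ are $e$-th roots of unity. Thus $\theta^e$ and $(\theta')^e$ are unramified outside $p$, including at the infinite places.

The embeddings $\tau:K\to\bar\Q$ correspond bijectively to the embeddings into $\bar\F_p$ of the residue fields of $K$ above $p$. By Raynaud's theorem \cite{Ray}, the restriction of $\theta$ to inertia at each $v\mid p$ is a product of the corresponding fundamental characters, with exponents $n_\tau\in\{0,1\}$. Class field theory then shows that, for every unit $u$ of $K$, the algebraic integer
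\begin{equation}\label{unit}
\prod_\tau\tau(u)^{en_\tau}-1
\end{equation}
maps to zero in $\bar\F_p$.

For each of the finitely many non-constant families $(n_\tau)$, Dirichlet's unit theorem provides a unit for which \eqref{unit} is non-zero. Hence the family is constant when $p$ is large. As $\theta\theta'=\bar\eps$, one of $\theta$ and $\theta'$ is then unramified at all places above $p$. Its order divides $n_0:=eh$, where $h$ is the class number of $K$.
\end{proof}

\subsection{The irreducible case}

\begin{lem}\label{irreducible}
Let $v_1$ be a finite place of $K$ not above $S$. There exists a constant $p_3$, depending only on $K$, $S$, $g$ and $v_1$, with the following property. If $(P,\rho)$ is a Frey pair for $p>p_3$, with $\rho$ modular and $\bar\rho$ irreducible, then
\[
\Tr\bar\rho(\Frob_{v_1})\neq\pm(\Nm v_1+1).
\]
\end{lem}

\begin{proof}
We may assume that $v_1\nmid p$, so that $\bar\rho$ is unramified at $v_1$.

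We first check that $\bar\rho$ remains irreducible over $K(\zeta_p)$. If not, it is induced from the quadratic subextension of $K(\zeta_p)/K$, which is ramified at every $v\mid p$. The image of $\bar\rho$ then has order prime to $p$, so the image of inertia at $v$ is cyclic. A generator exchanges the two lines of the induced representation, and so it has order $2$ in $\PGL_2(\bar\F_p)$.

On the other hand, let $\omega_n$ be a fundamental character of level $n=2[k_v:\F_p]$. By Raynaud's theorem, and because $\det\bar\rho=\bar\eps$, the ratio of the two inertial characters at $v$ is $\omega_n^k$, where $k=\sum_{i=0}^{n-1}\pm p^i$. Since $0<2|k|<p^n-1$, this ratio has order greater than $2$. This is a contradiction.

We now apply Theorem~\ref{bd}(2), taking for $\Sigma$ the set of places above $S\cup\{p\}$. At a place above $S$, we take $\rho_v=\rho|_{G_{K_v}}$. Its conductor is at most that of $P$, which is bounded in terms of $g$ and $K_v$ \cite{BK}. At a place above $p$, the representation $\bar\rho$ is finite with determinant $\bar\eps$, and $K_v/\Q_p$ is unramified. By Fontaine--Laffaille theory \cite{FL}, it has a crystalline lift of weight two, and we take this to be $\rho_v$.

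We obtain a Hilbert newform $f$ of parallel weight $2$ and trivial character which gives rise to $\bar\rho$. Its level divides an ideal which is supported above $S$ and depends only on $K$, $S$ and $g$. There are finitely many such newforms. For each of them, the algebraic integer
\[
a_{v_1}(f)^2-(\Nm v_1+1)^2
\]
is non-zero, because $|a_{v_1}(f)|\leq 2\sqrt{\Nm v_1}$ \cite{Bla}. It suffices to take $p_3$ larger than the absolute values of the norms of these numbers.
\end{proof}

\subsection{Proof of Theorem~\ref{general}}

Let $(a,b,c)$ be a non-trivial primitive solution of \eqref{gfe} with $c$ even, and suppose that $\ell_0\nmid c$. We must bound $p$. The integers $Aa$, $Bb$ and $Cc$ are pairwise coprime, so $A$ and $B$ are odd. The set $S$ of primes dividing $qrABC$ therefore does not contain $2$. Put
\[
t:=\frac{Cc^p}{Bb^r},\qquad\text{so that}\qquad 1-t=-\frac{Aa^q}{Bb^r}.
\]
Then $t\neq0,1$ and $v_2(t)\geq p$. We work with the curve \eqref{curve} for $N=N_0$. Let $\rho$ be an extension of $W_{t,p}(\psi,\varphi)$ to $G_{K_0}$. Since $v_2(t)\geq p$, the parameter $t$ avoids the finite set of Proposition~\ref{modular} when $p$ is large. We may thus assume that $\rho$ is modular.

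Let $P\subseteq J_t$ be the abelian subvariety whose Tate module is the sum of the eigenspaces $W_{t,s}(\psi^k,\varphi^k)$, for $k\in(\Z/N_0\Z)^\times$. It is cut out by a Galois-stable idempotent of the rational group algebra of $\mu_{N_0}\times\mu_{N_0}$, so it is defined over $\Q$. Its dimension is at most $(N_0-1)^2$, and $\rho\subseteq V_p(P)$ by the proof of Lemma~\ref{descent}.

We claim that $(P,\rho)$ is a Frey pair over $K_0$. Let $l\nmid qr$ be a prime, and take $s\neq l$. If $t$ and $1-t$ are units at $l$, then $P$ has good reduction at $l$. If $v_l(1-t)>0$, then Abhyankar's lemma shows that inertia at $l$ acts on each eigenspace of $V_s(P)$ through powers of $\gamma_1^{v_l(1-t)}$. Similarly, if $v_l(t)<0$, it acts through powers of $\gamma_\infty^{v_l(t)}$. By Lemma~\ref{sheaf}(2), $\gamma_1$ has order $q$ and $\gamma_\infty$ has order $r$ on these eigenspaces. The criterion of N\'eron--Ogg--Shafarevich gives the following two conclusions.
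\begin{enumerate}
\item If $l\nmid Cc$, then $P$ has potentially good reduction at $l$.
\item If $l\notin S$ and $l\nmid c$, then $P$ has good reduction at $l$. Indeed, $v_l(1-t)=qv_l(a)$ if $l\mid a$, and $v_l(t)=-rv_l(b)$ if $l\mid b$.
\end{enumerate}
If $l\notin S$ and $l\mid c$, then $v_l(t)=pv_l(c)$, and $P[p]\subseteq J_t[p]$ is finite at $l$ by Lemma~\ref{toric}. This proves the claim.

Suppose that $\bar\rho$ is reducible, and let $v_0$ be a place of $K_0$ above $\ell_0$. By (1), $P$ has potentially good reduction at $v_0$. The characteristic polynomial of a Frobenius element at $v_0$ on $V_p(P)$ then has integer coefficients, and its roots have absolute value $\sqrt{\Nm v_0}$ \cite{ST}. These roots lie in a finite set which does not depend on $p$ or on the solution. By Lemma~\ref{reducible}, if $p$ is large, one of them, say $\alpha$, satisfies $\alpha^{n_0}=1$ in $\bar\F_p$. As $\alpha^{n_0}\neq 1$ in $\bar\Q$, this bounds $p$.

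Suppose instead that $\bar\rho$ is irreducible, and let $v_1$ be a place of $K_0$ above $2$. By Lemma~\ref{descent},
\[
\Tr\bar\rho(\Frob_{v_1})=\pm(\Nm v_1+1).
\]
Since $2\notin S$, Lemma~\ref{irreducible} bounds $p$ in this case too. \qed

\section{The case of signature $(r,r,p)$}

When $q=r$ and $A=B=1$, the left-hand side of the equation factors, and an elliptic curve becomes available. For an elliptic curve, the reducible case can be excluded without knowing a prime of good reduction in advance.

\begin{proof}[Proof of Proposition~\ref{elliptic}]
Let $K=\Q(\zeta_r)^+$, and let $S$ be the set of primes dividing $2rC$. Put
\[
\vartheta:=\zeta_r+\zeta_r^{-1},\qquad \pi:=2-\vartheta,\qquad \beta:=a^2+\vartheta ab+b^2.
\]
The element $2+\vartheta$ is a unit, and $\pi$ generates the prime above $r$. We have
\begin{equation}\label{identity}
Cc^p=(a+b)\Nm_{K/\Q}(\beta)\qquad\text{and}\qquad 4\beta=(2+\vartheta)(a+b)^2+\pi(a-b)^2.
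\end{equation}
As $a$ and $b$ are coprime, $a+b$ and the conjugates of $\beta$ are pairwise coprime away from $r$. Hence $v(a+b)$ and $v(\beta)$ are multiples of $p$ at every place $v$ not above $S$.

Consider the elliptic curve
\[
E:\ Y^2=X\bigl(X^2+\pi(a-b)X+\pi\beta\bigr).
\]
By \eqref{identity}, its invariants are
\[
\Delta=-16(2+\vartheta)\pi^3\beta^2(a+b)^2,\qquad c_4=16\pi\bigl(\beta-(2+\vartheta)(a+b)^2\bigr).
\]
Let $v$ be a place not above $S$. If $v\nmid(a+b)\beta$, then $E$ has good reduction at $v$. Otherwise $c_4$ is a unit at $v$, so $E$ has multiplicative reduction, with $p\mid v(\Delta)$. Thus $(E,V_p(E))$ is a Frey pair.

Over a fixed totally real field, the elliptic curves which are not modular have only finitely many $j$-invariants \cite[Theorem~5]{FLHS}. The $j$-invariant of $E$ is a non-constant rational function of $a/b$, so $E$ is modular for all but finitely many coprime pairs $(a,b)$. Suppose that $\ell_0\mid c$. Then $|a^r+b^r|\geq\ell_0^{\,p}$, and so $E$ is modular when $p$ is large.

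Suppose that $E[p]\otimes\bar\F_p$ is reducible. Then $E[p]$ is reducible too, because complex conjugation has distinct eigenvalues in $\F_p$. By Lemma~\ref{reducible}, if $p$ is large, either $E$ or a curve $p$-isogenous to it has a point of order $p$ over an extension of $K$ of degree at most $n_0$. Merel's theorem \cite{Mer} bounds the order of such a point in terms of $n_0[K:\Q]$. So $E[p]\otimes\bar\F_p$ is irreducible for large $p$.

By \eqref{identity}, some place $v_1$ above $\ell_0$ divides $(a+b)\beta$. The curve $E$ has multiplicative reduction there, so the trace of $\Frob_{v_1}$ on $E[p]$ is $\pm(\Nm v_1+1)$. There are finitely many places above $\ell_0$, and Lemma~\ref{irreducible} bounds $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix a prime $\ell_0\nmid 2rC$. Let $(a,b,c)$ be a non-trivial primitive solution of \eqref{rrp} with $c$ even. If $p$ is large enough, Theorem~\ref{general} with $q=r$ and $A=B=1$ gives $\ell_0\mid c$. This contradicts Proposition~\ref{elliptic}.
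\end{proof}

\begin{proof}[Proof of Corollary~\ref{powers}]
Since $x$ and $y$ are odd, $z$ is even. If $m$ is even, then $x^m+y^m\equiv 2\pmod 4$ and there are no solutions. Otherwise, let $r$ be a prime factor of $m$. For each prime $p\mid n$, the triple $(x^{m/r},y^{m/r},z^{n/p})$ is a non-trivial primitive solution of \eqref{rrp} with $C=1$. By Theorem~\ref{kraus} if $r=3$, and by Theorem~\ref{main} if $r\geq5$, the prime $p$ is bounded in terms of $m$.

As $n\geq 4$, it is divisible by $4$, $6$, $9$ or a prime $p\geq 5$. Hence $n$ has a divisor $n'\geq 4$ in a finite set depending only on $m$. We have $2/m+1/n'<1$, so Theorem~\ref{dg} leaves finitely many pairs $(x,y)$. Each of them gives finitely many $(z,n)$, because $|z|\geq 2$.
\end{proof}

\end{document}
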